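\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\va}{\varepsilon}
\newcommand{\lda}{\lambda}
\newcommand{\om}{\Omega}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{\bf\Large Liouville theorem and universal estimates for the Lane--Emden equation with exponents larger than five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-0.8cm}
{\bf Abstract}
We prove that, for $p>5$ and in every dimension, the Dirichlet problem for $-\Delta u=u^p$ in a half-space has no positive classical solution. No boundedness, growth, monotonicity or stability is assumed. The proof combines blow up analysis with the Pohozaev identity. It shows that positive solutions satisfy a universal local energy bound, optimal universal $L^q$ bounds, and a universal pointwise bound near a smooth boundary. For $n\ge4$ the energy bound fails just below $p=5$. The results also hold for coupled gradient systems.

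\section{Introduction}
The Dirichlet problem
\be\label{LE}
\begin{cases}
-\Delta u=u^p\quad\mbox{in }\R^n_+,\qquad u=0\quad\mbox{on }\pa\R^n_+,\\
u>0\ \mbox{ in }\R^n_+\quad\mbox{and}\quad u\in C^2(\R^n_+)\cap C(\overline{\R^n_+}),
\end{cases}
\ee
where $n\ge3$, $p>1$ and $\R^n_+=\{x_n>0\}$, arises when a superlinear elliptic problem is blown up at a boundary point. Using the Kelvin transformation and moving planes, Gidas-Spruck \cite{GS} proved that it has no solution if $p\le\frac{n+2}{n-2}$.

For larger $p$, nonexistence has been obtained under additional hypotheses on $u$. Bounded solutions were excluded by Dancer \cite{D1} for $p<\frac{n+1}{n-3}$, by Farina \cite{F} in a larger range, and by Chen-Lin-Zou \cite{CLZ} for all $p$. Dupaigne-Sirakov-Souplet \cite{DSS} excluded solutions which are monotone in $x_n$, and hence those which are bounded on finite strips. Dupaigne-Farina-Petitt \cite{DFP} treated solutions which are stable outside a compact set. Results of these types for the Lane--Emden system were recently proved by Li-Souplet \cite{LS1,LS2} and Cheng-Huang-Zou \cite{CHZ}. These works leave open the case of arbitrary classical solutions with supercritical $p$; see the introductions of \cite{DSS,LS2}. The difficulty is that the method of moving planes cannot be started without a bound near the boundary.

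A related question is which local estimates hold for all positive solutions. For $p<\frac{n+2}{n-2}$ there is a universal pointwise bound, see Pol\'a\v cik-Quittner-Souplet \cite{PQS}. For $p=\frac{n+2}{n-2}$ there is a universal energy bound, which follows from Schoen's Harnack inequality, see Li-Zhang \cite{LZ}. In the supercritical case, the partial regularity theory of Pacard \cite{P} and the blow up analysis of Wang-Wei \cite{WW} take an energy bound as a hypothesis.

In this paper we settle both questions for all $p>5$ and all $n\ge 3$. The proofs apply to the system
\be\label{S}
-\Delta u_i=\pa_iF(u),\qquad u_i\ge0,\qquad i=1,\dots,N.
\ee
We always assume that $F\in C^1([0,\infty)^N)$ is homogeneous of degree $p+1$, that $F(z)>0$ for $z\ne0$, and that $\pa_iF\ge0$ for all $i$. This includes the equation in \eqref{LE}. It also includes
\be\label{two}
-\Delta u=\alpha_1u^p+\beta u^{\frac{p-1}2}v^{\frac{p+1}2},\qquad
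-\Delta v=\alpha_2v^p+\beta v^{\frac{p-1}2}u^{\frac{p+1}2}
\ee
with $\alpha_1,\alpha_2,\beta>0$, whose critical fractional version was studied by Li-Bao \cite{LB}.

\begin{thm}\label{T1}
Let $n\ge3$ and $p>5$. If $u\in C^2(\R^n_+)\cap C(\overline{\R^n_+})$ solves \eqref{S} in $\R^n_+$ and vanishes on $\pa\R^n_+$, then $u\equiv0$. In particular, \eqref{LE} has no solution.
\end{thm}

This follows from a local estimate. We call an open set $\om$ a \emph{$\rho$-domain} if its boundary is $C^2$ and has interior and exterior tangent balls of radius $\rho$ at every point. A \emph{Dirichlet solution in a ball $B$} is a solution $u\in C^2(\om\cap B)\cap C(\overline\om\cap B)$ of \eqref{S} in $\om\cap B$ which vanishes on $\pa\om\cap B$.

\begin{thm}\label{T2}
Let $n\ge3$ and $p>5$. There exist $\delta,C>0$, depending only on $n$ and $F$, with the following property. If $\om$ is a $\rho$-domain, $x_0\in\pa\om$, $R\le\rho$, and $u$ is a Dirichlet solution in $B_R(x_0)$, then
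\[
|u|\le CR^{-\frac2{p-1}}\quad\mbox{\rm in }\ \om\cap B_{\delta R}(x_0).
\]
\end{thm}

Thus, in any bounded $C^2$ domain, the solutions of the Dirichlet problem are uniformly bounded near the boundary. De Figueiredo-Lions-Nussbaum \cite{FLN} obtained such a bound by moving planes, under a convexity assumption on the domain or a subcriticality assumption on the nonlinearity.

In the interior no pointwise bound is possible, since entire radial solutions can be rescaled. We prove the following instead.

\begin{thm}\label{T3}
Let $n\ge3$ and $p>5$. Every solution $u\in C^2(B_{2R})$ of \eqref{S} satisfies
\be\label{EN}
\int_{B_R}|\nabla u|^2+|u|^{p+1}\le C(n,F)\,R^{\,n-\frac{2(p+1)}{p-1}}
\ee
and
\be\label{LQ}
\int_{B_R}|u|^q\le C(n,F,q)\,R^{\,n-\frac{2q}{p-1}}\qquad\mbox{\rm for }\ 0<q<\tfrac32(p-1).
\ee
\end{thm}

The range of $q$ is optimal. Indeed, the regular positive radial solution of $-\Delta u=u^p$ in $\R^3$ is asymptotic to $c|y|^{-2/(p-1)}$ at infinity, so as a function on $\R^3\times\R^{n-3}$ it violates \eqref{LQ} for $q=\frac32(p-1)$. The number $5$ cannot be lowered either.

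\begin{thm}\label{T4}
There exists $\va>0$ such that, for $n\ge4$ and $5-\va<p<5$, the estimate \eqref{EN} is false for positive solutions of $-\Delta u=u^p$.
\end{thm}

We make no claim about \eqref{LE} when $\frac{n+2}{n-2}<p\le5$.

Our argument resembles that of Li-Bao \cite[Section 5]{LB}, which follows Caffarelli-Jin-Sire-Xiong \cite{CJSX}. They control a system through the sum of its components, rescale at extremal radii, normalize the solution, and pass the Pohozaev integral to the limit. There B\^ocher's theorem gives a contradiction. We rescale at an extremal ball, normalize by the energy, and pass the Pohozaev identity for all vector fields to the limit. The role of B\^ocher's theorem is played by a dimension bound: when $p>5$, the limit of the normalized energies has dimension at least $n-2$. The extremal choice of the ball forces a smaller dimension.

Several tools are borrowed. The monotonicity formula and the small energy estimate are due to Pacard \cite{P}. Limits of energy measures were studied, under an energy bound, by Lin \cite{Lin} and Wang-Wei \cite{WW}. The dimension bound is a weak form of a result of Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite{ADHR}; see also Ambrosio-Soner \cite{AS}. The covering argument for \eqref{LQ} is that of Cheeger-Naber \cite{CN}. Excluding self-similar profiles at the boundary by an integral identity goes back to Schoen-Uhlenbeck \cite{SU} and Giga-Kohn \cite{GK}. We prove the versions that we need.

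The plan is as follows. Section \ref{S2} contains the Pohozaev identities and the small energy estimates. Theorem \ref{T3} is proved in Section \ref{S3}, Theorems \ref{T1} and \ref{T2} in Section \ref{S4}, and Theorem \ref{T4} in Section \ref{S5}. Two auxiliary propositions are placed in Section \ref{S6}.

\section{Preliminaries}\label{S2}
\subsection{Notation}
In Sections \ref{S2}--\ref{S4} we assume $p>5$. Positive constants $c,C$ depend only on $n$ and $F$ unless stated otherwise. Put
\[
a:=\frac2{p-1},\qquad m:=2a+2=\frac{2(p+1)}{p-1}.
\]
Then $ap=a+2$, $a(p+1)=m$ and $\frac12-\frac1{p+1}=\frac1m$. The condition $p>5$ means that $2<m<3$.

Let $w:=u_1+\dots+u_N$, which is comparable to $|u|$. Since $z\cdot\nabla F(z)=(p+1)F(z)$ and $\pa_iF\ge0$, we have
\be\label{sum}
cw^p\le-\Delta w\le Cw^p.
\ee

By elliptic regularity, a Dirichlet solution is $C^1$ up to $\pa\om\cap B$. We extend it by zero to a locally Lipschitz function in $B$. We write $\nu$ for the outer unit normal, and $\sigma$ for the measure $|\nabla u|^2d\mathcal H^{n-1}$ on $\pa\om$. Ordinary solutions in $B$ correspond to $\om=\R^n$ and $\sigma=0$. In a $\rho$-domain, the tangent balls give
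\be\label{geo}
(y-x)\cdot\nu(y)\ge-\frac{|y-x|^2}{2\rho},\qquad
|\nu(y)-\nu(y')|\le\frac{|y-y'|}{\rho}
\ee
for $x\in\overline\om$ and $y,y'\in\pa\om$.

Define
\[
e(u):=|\nabla u|^2+(p+1)F(u),\qquad L:=\tfrac12|\nabla u|^2-F(u),
\]
\[
D_xu(y):=(y-x)\cdot\nabla u(y)+au(y),
\]
and
\begin{align*}
\Theta(x,r)&:=r^{m-n}\int_{B_r(x)}e(u),&
M(x,r)&:=r^{a+2-n}\int_{B_{2r}(x)}|u|^p,\\
I(x,r)&:=\int_{B_r(x)}\frac{|D_xu(y)|^2}{|y-x|^{n+2-m}}\,dy,&
W(x,r)&:=r^{m-n-2}\int_{B_r(x)}|D_xu|^2.
\end{align*}
These four quantities and the system are invariant under the rescaling $u\mapsto\lda^au(x_0+\lda\,\cdot)$. Summing a geometric series gives
\be\label{WI}
\sum_{j\ge0}W(x,\lda^jr)\le2I(x,r)\qquad\mbox{for }\ 0<\lda\le1/2.
\ee

\begin{prop}\label{mass}
If $u$ is a solution in $B_{4r}(x)$, then $M(x,r)\le C$.
\end{prop}
\begin{proof}
Let $x=0$ and $r=1$. Take $0\le\zeta\in C_c^\infty(B_4)$ equal to $1$ on $B_2$, and $k=2p/(p-1)$. By \eqref{sum} and the H\"older inequality,
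\[
\int w^p\zeta^k\le C\int w\zeta^{k-2}\le C\Big(\int w^p\zeta^k\Big)^{1/p}.\qedhere
\]
\end{proof}

\subsection{Pohozaev Identities}
Let $u$ be a Dirichlet solution in $B$. Testing the system with $u\phi$ gives
\be\label{I1}
\int\big(|\nabla u|^2-(p+1)F(u)\big)\phi=\frac12\int|u|^2\Delta\phi
\qquad\mbox{for }\ \phi\in C^2_c(B).
\ee
The tensor $\pa_ju\cdot\pa_lu-L\delta_{jl}$ is divergence free in $\om\cap B$. Hence, summing over repeated indices,
\be\label{I2}
\int(\pa_ju\cdot\pa_lu-L\delta_{jl})\,\pa_jX_l=\frac12\int X\cdot\nu\,d\sigma
\qquad\mbox{for }\ X\in C^1_c(B;\R^n).
\ee

\begin{prop}\label{mono}
Let $\om$ be a $\rho$-domain, $x\in\overline\om$, and $u$ a Dirichlet solution in $B_{2r}(x)$. Then
\[
I(x,r)\le C\Theta(x,2r)+C\Theta(x,2r)^{\frac2{p+1}}
+\frac1{\rho}\int_0^{2r}s^{m-n+1}\sigma(B_s(x))\,ds.
\]
\end{prop}
\begin{proof}
Let $x=0$, and consider the Pohozaev integral
\[
P(s):=s^{m-n}\int_{B_s}L+\frac a2s^{m-n-1}\int_{\pa B_s}|u|^2.
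\]
It is locally Lipschitz for $s>0$, and $P(0+)=0$ because $m>2$.

The vector field $\sum_i(D_0u_i)\nabla u_i-Ly$ has divergence $(m-n)L$ in $\om$. Its normal component on $\pa\om$ is $\frac12|\nabla u|^2\,y\cdot\nu$. Therefore, for a.e.\ $s$,
\[
(m-n)\int_{B_s}L+s\int_{\pa B_s}L
=\frac1s\int_{\pa B_s}D_0u\cdot(D_0u-au)+\frac12\int_{B_s}y\cdot\nu\,d\sigma.
\]
The second term of $P$ has derivative $as^{m-n-2}\int_{\pa B_s}u\cdot D_0u$. It follows that
\[
P'(s)=s^{m-n-2}\int_{\pa B_s}|D_0u|^2+\frac12s^{m-n-1}\int_{B_s}y\cdot\nu\,d\sigma.
\]
By \eqref{geo}, for $r<t<2r$,
\[
I(0,r)\le P(t)+\frac1\rho\int_0^{2r}s^{m-n+1}\sigma(B_s)\,ds.
\]
Now average over $t\in(r,2r)$ and apply the H\"older inequality to $\int|u|^2$.
\end{proof}

\subsection{Small Energy Estimates}
\begin{prop}\label{pick}
There exists $\va_1>0$ with the following property. Let $\om$ be a $\rho$-domain, $r\le\rho$, and $u$ a Dirichlet solution in $B_{3r}(x_0)$. If $I(x,r)\le\va_1$ for all $x\in\om\cap B_r(x_0)$, then $|u|\le(4/r)^a$ in $B_{r/2}(x_0)$.
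\end{prop}
\begin{proof}
We select a point as in \cite[Section 5.1]{LB}. Let $\bar x$ maximize
\[
h(x):=(r-|x-x_0|)^a|u(x)|\quad\mbox{in }\ \overline{B_r(x_0)}.
\]
It suffices to show that $h(\bar x)\le2^a$. Suppose not. Then $\bar x\in\om$ and
\[
\lda:=|u(\bar x)|^{-1/a}<\tfrac12(r-|\bar x-x_0|).
\]
So $\tilde u(y):=\lda^au(\bar x+\lda y)$ satisfies $|\tilde u(0)|=1$ and $|\tilde u|\le2^a$ in $B_1$. It is a Dirichlet solution for a $1$-domain, and elliptic estimates give $|\nabla\tilde u|\le C$ in $B_{1/2}$. Hence $|D_0\tilde u|\ge a/2$ in a ball of fixed radius around $0$. This gives $I(\bar x,r)\ge c$, which is a contradiction if $\va_1<c$.
\end{proof}

\begin{prop}\label{eps}
There exist $\va_0,C_0>0$ such that, if $u$ is a solution in $B_r(x)$ and $\Theta(x,r)\le\va_0$, then
\[
|u|\le C_0r^{-a}\ \mbox{\rm\ in }B_{r/2}(x),\qquad
\int_{B_{r/4}(x)}e(u)\le Cr^{n-2}\inf_{B_{r/4}(x)}w^2.
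\]
\end{prop}
\begin{proof}
For the first bound, apply Proposition \ref{pick} with radius $r/8$ at each point of $B_{r/2}(x)$. Its hypothesis holds by Proposition \ref{mono} if $\va_0$ is small.

Then $0\le-\Delta w\le Cr^{-2}w$ and $F(u)\le Cr^{-2}w^2$ in $B_{r/2}(x)$. The second bound follows from the Harnack inequality for $w$ in $B_{r/3}(x)$, and from \eqref{I1} with a cut-off function supported in that ball.
\end{proof}

\section{Universal Interior Estimates}\label{S3}
\subsection{Proof of \eqref{EN}}
The main step of the paper is the following lemma.

\begin{lem}\label{key}
If $u$ is a solution in a neighborhood of $\overline{B_{2r}(x)}$ and $\Theta(x,r)\ge\va_0$, then
\[
\Theta(x,r)\le CM(x,r)^3.
\]
\end{lem}

From it we shall deduce a more precise form of the energy bound.

\begin{lem}\label{lin}
If $u$ is a solution in $B_{16r}(x)$, then
\[
\int_{B_r(x)}e(u)\le Cr^{n-2}\inf_{B_r(x)}w^2\le Cr^{n-m}.
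\]
\end{lem}

Covering $B_R$ by balls of radius $R/16$, we obtain \eqref{EN} from Lemma \ref{lin}. It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{key}]
\emph{Step 1. Choice of the ball.}
Let $u$ be a solution near $\overline{B_2}$. Consider the pairs $(x,r)$ with $B_{2r}(x)\subset B_2$ and $\Theta(x,r)\ge\va_0$. Since $e(u)$ is bounded, $\Theta(x,r)=O(r^m)$, so these pairs form a compact set. On this set $M>0$. If it is not empty, $\Theta^{1/3}/M$ attains its maximum there, and we can rescale a maximizing pair to $(0,1)$.

Suppose that the lemma is false. We then obtain solutions $u^k$ near $\overline{B_2}$ such that
\[
\theta_k:=\Theta_k(0,1)\ge\va_0,\qquad
Q_k:=\frac{\theta_k^{1/3}}{M_k(0,1)}\to\infty,
\]
and such that, whenever $B_{2r}(x)\subset B_2$ and $\Theta_k(x,r)\ge\va_0$,
\be\label{ext}
\Big(\frac{\Theta_k(x,r)}{\theta_k}\Big)^{1/3}
\le r^{a+2-n}\,\frac{\int_{B_{2r}(x)}|u^k|^p}{\int_{B_2}|u^k|^p}.
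\ee
Here the index $k$ marks the quantities associated with $u^k$.

\emph{Step 2. The limit of the Pohozaev identity.}
For every ball $B_{2r}(x)\subset B_2$, either $\Theta_k(x,r)<\va_0\le\theta_k$ or \eqref{ext} holds. Hence the measures $\theta_k^{-1}e(u^k)\,dx$ are locally uniformly bounded in $B_2$. Along a subsequence,
\[
\theta_k^{-1}|\nabla u^k|^2dx\rightharpoonup\mu,\qquad
\theta_k^{-1}\pa_ju^k\cdot\pa_lu^k\,dx\rightharpoonup A_{jl}\,\mu
\qquad\mbox{in }\ B_2,
\]
where, $\mu$-a.e., the matrix $A$ is symmetric and nonnegative with trace $1$.

By the H\"older inequality and $\theta_k\ge\va_0$,
\be\label{L2}
\int_{B_2}|u^k|^2\le CM_k(0,1)^{2/p}=CQ_k^{-2/p}\theta_k^{2/(3p)}=o(\theta_k).
\ee
So \eqref{I1} gives $\theta_k^{-1}(p+1)F(u^k)\,dx\rightharpoonup\mu$. Consequently,
\[
\theta_k^{-1}e(u^k)\,dx\rightharpoonup2\mu,\qquad
\theta_k^{-1}L_k\,dx\rightharpoonup\frac1m\,\mu,\qquad
\mu(\overline{B_1})\ge\frac12.
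\]
Dividing \eqref{I2} by $\theta_k$ and letting $k\to\infty$, we get
\[
\mathrm{div}\Big(\big(A-\tfrac1m\mathrm{Id}\big)\mu\Big)=0\quad\mbox{in }\ B_2.
\]

Now we use $p>5$. Since $1/m>1/3$, at most two eigenvalues of $A$ can equal $1/m$. Thus $A-\frac1m\mathrm{Id}$ has rank at least $n-2$. By Proposition \ref{dim}, there exist $r_0\in(0,1/2)$ and a Borel set $E\subset\overline{B_1}\cap\mathrm{supp}\,\mu$ such that
\be\label{E}
\mu(E)>0,\qquad \mu(B_r(x))\le r^{\,n-2-a/4}\quad\mbox{for }\ x\in E,\ r<r_0.
\ee

\emph{Step 3. The contradiction.}
Fix $r<r_0$, and let $\{x_i\}$ be a maximal $r$-separated subset of $E$. It is finite, the balls $B_r(x_i)$ cover $E$, and the balls $B_{2r}(x_i)\subset B_2$ have overlap at most $C(n)$.

For each $i$ we have $\Theta_k(x_i,r)\ge\va_0$ for all large $k$. Otherwise, Proposition \ref{eps} and \eqref{L2} would give, along a subsequence,
\[
\int_{B_{r/4}(x_i)}e(u^k)\le Cr^{-2}\int_{B_2}|u^k|^2=o(\theta_k),
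\]
contrary to $x_i\in\mathrm{supp}\,\mu$.

We can therefore sum \eqref{ext} over $i$ and let $k\to\infty$. Using lower semicontinuity on open balls, we obtain
\[
\sum_i\mu(B_r(x_i))^{1/3}\le Cr^{\frac{n-m}3+a+2-n}=Cr^{\frac a3-\frac23(n-2)}.
\]
Together with \eqref{E}, this gives
\[
\mu(E)\le\sum_i\mu(B_r(x_i))
\le r^{\frac23(n-2)-\frac a6}\sum_i\mu(B_r(x_i))^{1/3}\le Cr^{a/6}.
\]
Letting $r\to0$ contradicts $\mu(E)>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lin}]
Let $x=0$ and $r=1$. Proposition \ref{mass} gives $M(0,4)\le C$, and hence $\inf_{B_1}w\le C$. This is the second inequality.

If $\Theta(0,4)\le\va_0$, the first inequality follows from Proposition \ref{eps}. Otherwise, by Lemma \ref{key},
\[
\va_0\le\Theta(0,4)\le CM(0,4)^3\le C.
\]
So $\int_{B_1}e(u)\le C$ and $\int_{B_8}w^p\ge c$. The Green function of $B_{12}$ has a positive lower bound on $B_8\times B_8$. Hence \eqref{sum} yields $\inf_{B_1}w\ge c$, and the first inequality follows in this case too.
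\end{proof}

\subsection{Proof of \eqref{LQ}}
We need the following lemma.

\begin{lem}\label{plane}
For every $\lda\in(0,1/2)$ there exists $\eta>0$ with the following property. If $u$ is a solution in $B_{8r}(x_0)$ and $\Theta(x_0,r)\ge\va_0$, then the set
\[
\{x\in B_r(x_0):\ W(x,5r)\le\eta\}
\]
lies within distance $\lda r$ of an affine subspace of dimension $n-3$.
\end{lem}
\begin{proof}
Let $x_0=0$ and $r=1$, and suppose the contrary. Then there are solutions $u^k$ in $B_8$ with $\Theta_k(0,1)\ge\va_0$, and points $z_0^k,\dots,z_{n-2}^k\in B_1$ with $W_k(z^k_i,5)\to0$. Each of these points after the first has distance at least $\lda$ from the affine span of the preceding ones. We may assume that $z_i^k\to z_i$, and the limits span an affine subspace $\Pi$ of dimension $n-2$.

By \eqref{EN}, a subsequence of $u^k$ converges to some $u$, weakly in $H^1(B_4)\cap L^{p+1}(B_4)$ and strongly in $L^p(B_4)$. Lemma \ref{key} gives $\int_{B_2}|u|^p\ge c$.

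Moreover, $D_{z_i}u=0$ in $B_4$ for all $i$. Subtracting these equations, we see that $u$ is constant in the directions of $\Pi$. It is also homogeneous of degree $-a$ about $z_0$. Hence, in $B_3(z_0)\supset B_2$,
\[
|u|^{p+1}=\mathrm{dist}(\cdot,\Pi)^{-m}\,g,
\]
where $g$ depends only on the angle around $\Pi$. Since $m>2$, integrability forces $g=0$. This is a contradiction.
\end{proof}

To prove \eqref{LQ}, it suffices by scaling and covering to bound $\int_{B_1}|u|^q$ for solutions in $B_{30}$. Fix $\lda\in(0,1/2)$ and the corresponding $\eta$. Call $j\ge0$ \emph{exceptional} for $x\in B_1$ if $W(x,5\lda^j)>\eta$. By \eqref{EN}, Proposition \ref{mono} and \eqref{WI}, each $x$ has at most $K=K(n,F,\lda)$ exceptional indices.

For $l\ge1$, let
\[
E_l:=\{x\in B_1:\ |u(x)|>C_0\lda^{-al}\}.
\]
By Proposition \ref{eps}, $\Theta(x,\lda^j)>\va_0$ for $x\in E_l$ and $0\le j\le l$. Divide $E_l$ into at most $(l+1)^K$ classes, according to the set of exceptional indices below $l$.

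Fix one class, and a ball of radius $\lda^j$, $j<l$, centered in it. The part of the class in this ball can be covered by $C_1\lda^{-n}$ balls of radius $\lda^{j+1}$ centered in the class, where $C_1=C_1(n)$. If $j$ is not exceptional, then $C_1\lda^{3-n}$ balls suffice by Lemma \ref{plane}. By induction on $j$,
\[
|E_l|\le C(l+1)^K\lda^{-3K}(C_1\lda^3)^l.
\]
Since $aq<3$, we can choose $\lda$ with $C_1\lda^{3-aq}<1$. Then $\sum_l\lda^{-aql}|E_l|\le C(n,F,q)$, and \eqref{LQ} follows. This completes the proof of Theorem \ref{T3}.

\section{Liouville Theorem}\label{S4}
The half-space is a $\rho$-domain for every $\rho$. So Theorem \ref{T1} follows from Theorem \ref{T2} by taking $x_0=0$ and letting $R\to\infty$.

We prove Theorem \ref{T2} in two parts. First we extend the energy bound up to the boundary. Then we show that the energy is small at a scale which is bounded below.

\subsection{An Energy Bound up to the Boundary}
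Let $d(x):=\mathrm{dist}(x,\pa\om)$.

\begin{lem}\label{bd}
Let $\om$ be a $\rho$-domain, $x_0\in\pa\om$, $8r\le\rho$, and $u$ a Dirichlet solution in $B_{8r}(x_0)$. Then
\be\label{bd1}
\Theta(x_0,r)\le C,\qquad\sigma(B_r(x_0))\le Cr^{n-1-m},
\ee
and
\be\label{bd2}
\int_{B_{r/2}(x_0)\cap\{d\le\tau r\}}e(u)\le C\tau r^{n-m}\qquad\mbox{\rm for }\ 0<\tau\le1/4.
\ee
\end{lem}
\begin{proof}
We may assume that $x_0=0$, $r=1/8$, $\rho\ge1$ and $\nu(0)=-e_n$. Put $\mathcal E(s):=\int_{B_s}e(u)$, which is finite for $s<1$.

By \eqref{geo}, $\nu\cdot e_n\le-1/2$ on $\pa\om\cap B_1$. Taking $X=-\zeta e_n$ in \eqref{I2}, with a cut-off function $\zeta$, we get
\be\label{rel}
\sigma(B_s)\le\frac{C}{s'-s}\,\mathcal E(s')\qquad\mbox{for }\ 0<s<s'\le1/2.
\ee

Next we estimate the energy near $\pa\om$ by $\sigma$. Let $y\in\pa\om\cap B_{1/2}$, $0<t\le1/8$ and $z=y-t\nu(y)$. Then $B_t(z)\subset\om\cap B_1$. The function $w$ is nonnegative and superharmonic there, and $w(y)=0$. Comparison with a radial harmonic function in $B_t(z)\setminus B_{t/16}(z)$ gives
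\[
\inf_{B_{t/16}(z)}w\le Ct|\nabla u(y)|.
\]
By Lemma \ref{lin},
\be\label{hopf}
t^{-n}\int_{B_{t/16}(y-t\nu(y))}e(u)\le C|\nabla u(y)|^2.
\ee

Let $h\le1/16$ and $s+2h\le1/2$. We integrate \eqref{hopf} over $y\in\pa\om\cap B_{s+2h}$ and $0<t<2h$. Consider $x\in\om\cap B_s$ with $d(x)\le h$, and let $\bar y$ be its nearest boundary point. By \eqref{geo}, $x\in B_{t/16}(y-t\nu(y))$ whenever
\[
|y-\bar y|<d(x)/100,\qquad|t-d(x)|<d(x)/100.
\]
These pairs $(y,t)$ have measure at least $c$ with respect to $t^{-n}\,d\mathcal H^{n-1}(y)\,dt$. By Fubini's theorem,
\be\label{layer}
\int_{B_s\cap\{d\le h\}}e(u)\le Ch\,\sigma(B_{s+2h}).
\ee

The set $\om\cap B_s\cap\{d>h\}$ is covered by $Ch^{-n}$ balls of radius $h/2$ centered in it. By \eqref{EN}, it carries energy at most $Ch^{-m}$.

For $1/4\le s<s'\le1/2$, take $h=\vartheta(s'-s)$ with $\vartheta\le1/4$. Then \eqref{rel} and \eqref{layer} give
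\[
\mathcal E(s)\le C\vartheta\,\mathcal E(s')+C\vartheta^{-m}(s'-s)^{-m}.
\]
Fix $\vartheta$ with $C\vartheta\le1/16$, and iterate along $s_i=\frac12-2^{-i-2}$. Since $2^m<8$ and $\mathcal E(1/2)<\infty$, we obtain $\mathcal E(1/4)\le C$. Now \eqref{bd1} follows from \eqref{rel}, and \eqref{bd2} follows from \eqref{layer}.
\end{proof}

\subsection{An Upper Bound near the Boundary}
The next lemma shows that a solution which is almost homogeneous about a boundary point is small. Let $\Psi(t):=(1-2t)_+^5$, so that $\Psi\ge0$, $\Psi'\le0$ and $\Psi''\ge0$. Below, $\Psi$ and its derivatives are evaluated at $|x|^2/2$.

\begin{lem}\label{poh}
Let $\om$ be a $1$-domain with $0\in\pa\om$ and $\nu(0)=-e_n$, and let $u$ be a Dirichlet solution in $B_2$. Then
\[
\int x_n\Big(|\Psi'|\,|\nabla u|^2+\frac a2\Psi''|u|^2\Big)
\le-\int D_0u\cdot\big(m\Psi'\pa_nu+ax_n\Psi''u\big).
\]
\end{lem}
\begin{proof}
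Take $X=\Psi e_n$ in \eqref{I2}. Since $\nu\cdot e_n\le0$ in $B_1$ and $x\cdot\nabla u=D_0u-au$, an integration by parts gives
\be\label{p1}
\int\Psi'D_0u\cdot\pa_nu+\frac a2\int x_n\Psi''|u|^2-\int x_n\Psi'L\le0.
\ee
Applying \eqref{I1} with $\phi=x_n\Psi'$, and using $\frac1{p+1}=\frac am$, we have
\be\label{p2}
\int x_n\Psi'L=\frac1m\int x_n\Psi'|\nabla u|^2
+\frac a{2m}\int x_n\big((n+2)\Psi''+|x|^2\Psi'''\big)|u|^2.
\ee
Finally, the identity $\int\mathrm{div}(x_n\Psi''|u|^2x)=0$ can be written as
\be\label{p3}
\int x_n\big((n+2)\Psi''+|x|^2\Psi'''\big)|u|^2
=\int x_n\Psi''\big((m-1)|u|^2-2u\cdot D_0u\big).
\ee
Insert \eqref{p2} and \eqref{p3} into \eqref{p1}, and multiply by $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We may assume that $x_0=0$, $R=1\le\rho$ and $\nu(0)=-e_n$. By \eqref{bd1} and Proposition \ref{mono}, $I(0,1/16)\le C$. Let $J$ be a large integer, to be fixed in terms of $n$ and $F$. By \eqref{WI}, there exists an integer $j\in[J,2J]$ with $W(0,2^{-j})\le C/J$.

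Replace $u$ by $2^{-ja}u(2^{-j}\,\cdot)$ and $\om$ by $2^j\om$. Then $\om$ is a $2^J$-domain and $u$ is a Dirichlet solution in $B_{2^J}$. By the choice of $j$, \eqref{bd1} and \eqref{geo},
\[
\|D_0u\|_{L^2(B_1)}\le CJ^{-1/2},\qquad\|u\|_{H^1(B_1)}\le C,\qquad
x_n\ge-2^{-J}\ \mbox{ in }\ \om\cap B_1.
\]
So Lemma \ref{poh} yields
\[
\int_{B_{1/2}}(x_n)_+|\nabla u|^2\le CJ^{-1/2}+C2^{-J}\le CJ^{-1/2}.
\]

Put $\tau=J^{-1/4}$. If $x\in\om\cap B_{1/2}$ and $x_n\le\tau$, then $x-2\tau e_n\notin\om$, and so $d(x)\le2\tau$. Using \eqref{bd2} on this part, we obtain
\[
\int_{B_{1/2}}|\nabla u|^2\le C\tau+C\tau^{-1}J^{-1/2}\le CJ^{-1/4}.
\]
Since $u=0$ in $B_{1/2}\cap\{x_n<-1/4\}$, the Poincar\'e inequality gives the same bound for $\int_{B_{1/2}}|u|^2$. Then \eqref{I1} gives
\[
\int_{B_{1/4}}e(u)\le CJ^{-1/4}.
\]

Let $x\in\om\cap B_{1/16}$ and $s\le1/8$. If $B_s(x)$ contains a point $y\in\pa\om$, then $B_s(x)\subset B_{2s}(y)$. Thus $\sigma(B_s(x))\le Cs^{n-1-m}$ by \eqref{bd1}. By Proposition \ref{mono},
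\[
I(x,1/16)\le CJ^{-\frac1{2(p+1)}}+C2^{-J}.
\]
Fix $J$ so large that the right side is at most $\va_1$. Proposition \ref{pick} gives $|u|\le64^a$ in $B_{1/32}$. Since $j\le2J$, the original solution satisfies $|u|\le2^{(2J+6)a}$ in $B_\delta$, where $\delta=2^{-2J-5}$.
\end{proof}

\section{Proof of Theorem \ref{T4}}\label{S5}
We construct solutions in $\R^3\times\R$ which are periodic in the last variable and have finite energy per period. They bifurcate from the three-dimensional bubble, in the spirit of Dancer \cite{D2}. Here the exponent is one of the unknowns.

Let $\langle y\rangle=(1+|y|^2)^{1/2}$ and $U=3^{1/4}\langle y\rangle^{-1}$, so that $-\Delta U=U^5$ in $\R^3$. We use two standard facts about $\mathcal L:=-\Delta_y-5U^4$, see \cite{BE}. It has exactly one negative eigenvalue $-\omega_0^2$, which is simple and has a radial, exponentially decaying eigenfunction $\varphi$. The regular radial solutions of $\mathcal Lz=0$ are the multiples of $Z:=y\cdot\nabla U+U/2$.

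Consider functions of $(y,t)$ which are radial in $y$, and even and $2\pi$-periodic in $t$. Define the Banach spaces
\begin{align*}
\mathcal Y&:=\Big\{f:\ \sup_{(y,t)}\,\langle y\rangle^4\|f\|_{C^{0,1/2}(B_1(y,t))}<\infty\Big\},\\
\mathcal X&:=\Big\{z:\ \sup_{(y,t)}\,\langle y\rangle\|z\|_{C^{2,1/2}(B_1(y,t))}<\infty,\quad \Delta_yz,\ \pa_t^2z\in\mathcal Y\Big\}.
\end{align*}
For $\omega>0$, the operator $-\Delta_y-\omega^2\pa_t^2$ is an isomorphism from $\mathcal X$ to $\mathcal Y$. On functions independent of $t$ it is inverted by the Newtonian potential. On functions of mean zero in $t$ it is inverted by an exponentially decaying kernel, which preserves the decay $\langle y\rangle^{-4}$. In particular, $|\nabla z|=O(\langle y\rangle^{-2})$ for $z\in\mathcal X$.

Multiplication by $U^4$ is compact from $\mathcal X$ to $\mathcal Y$. Hence $\mathcal L-\omega_0^2\pa_t^2$ is Fredholm of index zero. By Fourier expansion in $t$, its kernel is spanned by $Z$ and $\varphi\cos t$. Integrating by parts and counting dimensions, we see that its range consists of the functions orthogonal to these two. Here and below, integrals in $(y,t)$ are over one period.

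Let $\mathcal X_0:=\{z\in\mathcal X:\int U^4Zz=0\}$ and
\[
\mathcal G(\omega;z,p):=-(\Delta_y+\omega^2\pa_t^2)(U+z)-U^p(1+z/U)^p.
\]
This is a smooth map into $\mathcal Y$ for $(z,p)\in\mathcal X_0\times\R$ near $(0,5)$, and $\mathcal G(\omega;0,5)=0$. There $\pa_p\mathcal G=-U^5\log U$, which is orthogonal to $\varphi\cos t$. It is not orthogonal to $Z$, since $U^5Z=\frac16\mathrm{div}(yU^6)$ gives
\[
\int_{\R^3}U^5Z\log U=\frac1{12}\int_{\R^3}U^6.
\]
Therefore the kernel of $D_{(z,p)}\mathcal G(\omega_0;0,5)$ is spanned by $(\varphi\cos t,0)$, and its range consists of the functions orthogonal to $\varphi\cos t$. Moreover,
\[
\pa_\omega D_{(z,p)}\mathcal G(\omega_0;0,5)(\varphi\cos t,0)=2\omega_0\varphi\cos t
\]
is not in this range.

Proposition \ref{CR} gives a continuous curve $(\omega_s;z_s,p_s)$ of zeros of $\mathcal G$, with $p_s\to5$ and $z_s=s\varphi\cos t+o(s)$ as $s\to0$. For small $s\ne0$, the function
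\[
u(y,t):=U(y)+z_s(y,\omega_st)
\]
is a positive periodic solution of $-\Delta u=u^{p_s}$ in $\R^4$, and $\pa_tu\not\equiv0$. It satisfies $u=O(\langle y\rangle^{-1})$ and $|\nabla u|=O(\langle y\rangle^{-2})$.

Multiply the equation by $u$ and by $y\cdot\nabla_yu$, and integrate over one period. The terms at infinity vanish, and we get
\[
\int|\nabla_yu|^2=3\int L=\frac3m\int|\nabla u|^2,\qquad m=\frac{2(p_s+1)}{p_s-1}.
\]
Since $\pa_tu\not\equiv0$, it follows that $m>3$, that is, $p_s<5$. By continuity, the values $p_s$ cover an interval $(5-\va,5)$.

Finally, regard $u$ as a solution in $\R^n$, $n\ge4$. For large $R$ we have $\int_{B_R}|\nabla u|^2\ge c(u)R^{n-3}$. This contradicts \eqref{EN}, because $m>3$. Theorem \ref{T4} is proved.

\section{Appendix}\label{S6}
A stronger form of the first proposition is proved in \cite{ADHR}. The form used above has a short proof.

\begin{prop}\label{dim}
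Let $\mu$ be a nonnegative Radon measure in an open subset of $\R^n$. Let $T$ be a bounded Borel field of symmetric matrices such that $\mathrm{div}(T\mu)=0$ and $\mathrm{rank}\,T\ge k$ $\mu$-a.e. Then, for $\mu$-a.e.\ $x$ and every $\gamma<k$,
\[
\lim_{r\to0}r^{-\gamma}\mu(B_r(x))=0.
\]
\end{prop}
\begin{proof}
By the differentiation theorem for Radon measures, $\mu$-a.e.\ $x$ belongs to $\mathrm{supp}\,\mu$, has $\mathrm{rank}\,T(x)\ge k$, and satisfies
\be\label{leb}
\int_{B_r(x)}|T-T(x)|\,d\mu=o\big(\mu(B_r(x))\big)\quad\mbox{as }\ r\to0.
\ee
Fix such an $x$. Consider the probability measures $\mu_r(E):=\mu(x+rE)/\mu(B_r(x))$ on $B_1$. Let $\bar\mu$ be any weak limit in $B_1$ along a sequence $r\to0$. Then $\bar\mu(B_1)\le1$. By \eqref{leb} and $\mathrm{div}(T\mu)=0$,
\[
\int T(x)\nabla\phi\,d\bar\mu=0\qquad\mbox{for }\ \phi\in C^1_c(B_1).
\]
Thus $\xi\cdot\nabla\bar\mu=0$ for every $\xi$ in the range of $T(x)$.

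For $\lda<1/4$, it follows that the balls $\overline{B_\lda(\xi)}$, with $\xi$ in this range and $|\xi|\le1/2$, all have the same measure. We can choose $c(n)\lda^{-k}$ disjoint ones among them. Hence $\bar\mu(\overline{B_\lda})\le C(n)\lda^k$, and
\[
\limsup_{r\to0}\frac{\mu(B_{\lda r}(x))}{\mu(B_r(x))}\le C(n)\lda^k.
\]
Choose $\lda$ with $C(n)\lda^k<\frac12\lda^\gamma$. Then $g(r):=r^{-\gamma}\mu(B_r(x))$ satisfies $g(\lda r)\le\frac12g(r)$ for all small $r$. Therefore $g(r)\to0$.
\end{proof}

\begin{prop}\label{CR}{\rm\cite[Theorem 1.7]{CR}}
Let $X,Y$ be Banach spaces. Let $\mathcal G$ be a $C^2$ map from a neighborhood of $(\omega_0,0)\in\R\times X$ to $Y$ with $\mathcal G(\omega,0)=0$. Suppose that the kernel of $D_x\mathcal G(\omega_0,0)$ is spanned by $\xi\ne0$, and that its range has codimension one and does not contain $\pa_\omega D_x\mathcal G(\omega_0,0)\xi$. Then there is a continuous curve $s\mapsto(\omega_s,x_s)$ of zeros of $\mathcal G$ through $(\omega_0,0)$, with $x_s=s\xi+o(s)$.
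\end{prop}

\begin{thebibliography}{99}
\bibitem{AS} L. Ambrosio, H. M. Soner, A measure theoretic approach to higher codimension mean curvature flows, Ann. Scuola Norm. Sup. Pisa 25 (1997), 27--49.

\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler, Dimensional estimates and rectifiability for measures satisfying linear PDE constraints, Geom. Funct. Anal. 29 (2019), 639--658.

\bibitem{BE} G. Bianchi, H. Egnell, A note on the Sobolev inequality, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{CJSX} L. Caffarelli, T. Jin, Y. Sire, J. Xiong, Local analysis of solutions of fractional semi-linear elliptic equations with isolated singularities, Arch. Ration. Mech. Anal. 213 (2014), 245--268.

\bibitem{CN} J. Cheeger, A. Naber, Quantitative stratification and the regularity of harmonic maps and minimal currents, Comm. Pure Appl. Math. 66 (2013), 965--990.

\bibitem{CLZ} Z. Chen, C.-S. Lin, W. Zou, Monotonicity and nonexistence results to cooperative systems in the half space, J. Funct. Anal. 266 (2014), 1088--1105.

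\bibitem{CHZ} Z. Cheng, L.-H. Huang, W. Zou, Nonexistence of positive solutions stable outside a compact set for the Lane--Emden system in a half-space, arXiv:2611.10421.

\bibitem{CR} M. G. Crandall, P. H. Rabinowitz, Bifurcation from simple eigenvalues, J. Funct. Anal. 8 (1971), 321--340.

\bibitem{D1} E. N. Dancer, Some notes on the method of moving planes, Bull. Austral. Math. Soc. 46 (1992), 425--434.

\bibitem{D2} E. N. Dancer, New solutions of equations on $\R^n$, Ann. Scuola Norm. Sup. Pisa 30 (2001), 535--563.

\bibitem{FLN} D. G. de Figueiredo, P.-L. Lions, R. D. Nussbaum, A priori estimates and existence of positive solutions of semilinear elliptic equations, J. Math. Pures Appl. 61 (1982), 41--63.

\bibitem{DFP} L. Dupaigne, A. Farina, T. Petitt, Liouville-type theorems for the Lane--Emden equation in the half-space and cones, J. Funct. Anal. 284 (2023).

\bibitem{DSS} L. Dupaigne, B. Sirakov, Ph. Souplet, A Liouville-type theorem for the Lane--Emden equation in a half-space, Int. Math. Res. Not. (2022); arXiv:2003.11466.

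\bibitem{F} A. Farina, On the classification of solutions of the Lane--Emden equation on unbounded domains of $\R^N$, J. Math. Pures Appl. 87 (2007), 537--561.

\bibitem{GS} B. Gidas, J. Spruck, A priori bounds for positive solutions of nonlinear elliptic equations, Comm. Partial Differential Equations 6 (1981), 883--901.

\bibitem{GK} Y. Giga, R. V. Kohn, Characterizing blowup using similarity variables, Indiana Univ. Math. J. 36 (1987), 1--40.

\bibitem{LB} Y. Li, J. Bao, Liouville theorem and isolated singularity of fractional Laplacian system with critical exponents, arXiv preprint, May 2018.

\bibitem{LS1} Y. Li, Ph. Souplet, A Liouville theorem for the Lane--Emden system in the half-space, arXiv:2408.17007.

\bibitem{LS2} Y. Li, Ph. Souplet, Liouville theorem for monotone solutions of the Lane--Emden system in a half-space, arXiv:2611.02113.

\bibitem{LZ} Y. Y. Li, L. Zhang, Liouville-type theorems and Harnack-type inequalities for semilinear elliptic equations, J. Anal. Math. 90 (2003), 27--87.

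\bibitem{Lin} F.-H. Lin, Gradient estimates and blow-up analysis for stationary harmonic maps, Ann. of Math. 149 (1999), 785--829.

\bibitem{P} F. Pacard, Partial regularity for weak solutions of a nonlinear elliptic equation, Manuscripta Math. 79 (1993), 161--172.

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, I, Duke Math. J. 139 (2007), 555--579.

\bibitem{SU} R. Schoen, K. Uhlenbeck, Boundary regularity and the Dirichlet problem for harmonic maps, J. Differential Geom. 18 (1983), 253--268.

\bibitem{WW} K. Wang, J. Wei, Analysis of blow-up locus and existence of weak solutions for nonlinear supercritical problems, Int. Math. Res. Not. (2015).
\end{thebibliography}
\end{document}
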